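# Every Layer Counts: A Sharp Depth Hierarchy for Deep Gaussian Process Posteriors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deep Gaussian processes are priors obtained by composing Gaussian random fields. They are known to outperform single Gaussian processes, but the ergodicity of the prior has suggested that only a few layers can be useful. We prove that each additional layer can improve the posterior contraction rate by a power of the sample size $n$, and we find that power. For the Weierstrass function of smoothness $\beta$, the best rate attainable with $L$ layers is $n^{-\beta L/(2\beta L+1)}$, up to logarithms. The lower bound allows arbitrary widths, the usual radial kernels, skip connections and general light-tailed hyperpriors. The rate is attained with width three and squared exponential kernels, by the tempered posterior and, after an arbitrarily weak reweighting of the prior, by the ordinary posterior. For additive functions of $d$ variables, a process of fixed width with one kernel per layer needs exactly $d$ layers to reach the minimax exponent. The main tool is a general theorem which converts prior mass near a function into an approximation of that function using few inducing points.

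## 1. Introduction

### 1.1 Background

Damianou and Lawrence (2013) proposed compositions of Gaussian processes as priors on functions. The basic design question for these priors is how many layers to use.

One line of work studies the prior as the depth grows. Duvenaud et al. (2014) observed that deep samples degenerate. Dunlop, Girolami, Stuart and Teckentrup (2018) treated the layers as a Markov chain, proved collapse or ergodicity for several constructions, and proposed the mixing time as a measure of effective depth. Kozdoba and Mannor (2026) found the exact threshold for collapse with the squared exponential kernel. Dunlop et al. stressed that such results concern the prior alone. They asked how approximation power depends on the number of layers, and their experiments showed little gain beyond two or three.

A second line of work studies the posterior as the amount of data grows. Upper bounds on convergence rates were proved by Finocchio and Schmidt-Hieber (2023), Bachoc and Lagnoux (2021), Castillo and Randrianarisoa (2024), Abraham and Deo (2023), and Osborne and Teckentrup (2023). Giordano, Ray and Schmidt-Hieber (2022) showed that every centred Gaussian prior is suboptimal on a class where deep priors are nearly minimax. This separates depth one from larger depths, and they asked for similar limitations on deep processes of fixed depth. To our knowledge, no result has separated two depths that are both larger than one.

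For neural networks, depth separations follow from counting oscillations or linear pieces (Telgarsky, 2016; Yarotsky, 2017). Networks of growing depth also approximate the Weierstrass function very efficiently (Elbrächter et al., 2021; Daubechies et al., 2022). These arguments limit what a network with a given number of units can represent. A Gaussian process layer has infinitely many units and can already approximate every continuous function. A separation must therefore come from an upper bound on the probability of a small ball, under a law that is not Gaussian.

### 1.2 Our Contribution

We prove such bounds for the composition construction at every depth, together with matching constructions. In this summary, logarithmic factors are omitted.

- Theorem 3 shows that depth $L$ multiplies the effective smoothness of the Weierstrass function by exactly $L$. The best rate is $n^{-\beta L/(2\beta L+1)}$. A process with $L+1$ layers of width three therefore beats every admissible process with $L$ layers, however wide.
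- Theorem 4 concerns additive Hölder functions of $d$ variables and processes of fixed width with one kernel per layer. When $L$ divides $d$, the best rate is $n^{-\beta/(2\beta+d/L)}$. The minimax rate is attainable if and only if $L\ge d$.
- Both hierarchies hold for priors that collapse to constants geometrically fast in $L$ (Remark 5). The mixing time of the prior thus places no limit on the depth that is useful for inference.
- Theorem 6 applies to an arbitrary target. If a deep Gaussian process gives mass $e^{-S}$ to a small ball, then the centre of the ball is approximated by a finite network of the same depth with $O(S)$ inducing points per layer. This transfers lower bounds for finite networks to deep Gaussian processes.

### 1.3 Overview

We use the same continuous regression model as Giordano et al. (2022). On $D=[0,1]^d$ we observe

$$
dY(x)=f_0(x)\,dx+n^{-1/2}\,dZ(x),
$$

where $dZ$ is Gaussian white noise. For a prior $\Pi$ and $\rho\in(0,1]$, put

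$$
\Pi_\rho(E\mid Y)=\frac{\int_E\mathcal L_n^\rho\,d\Pi}{\int\mathcal L_n^\rho\,d\Pi},
\qquad
\mathcal L_n(f)=\exp\Big(\sqrt n\int(f-f_0)\,dZ-\frac n2\|f-f_0\|^2\Big).
$$

The case $\rho=1$ is the ordinary posterior. The case $\rho<1$ is the tempered posterior, which amounts to overstating the noise variance by the factor $1/\rho$. The posterior *contracts at $f_0$ at rate $\varepsilon_n$* if $\mathbb E\,\Pi_\rho(\|f-f_0\|>\varepsilon_n\mid Y)\to0$.

Section 2 defines the priors and section 3 states the main results. Sections 4 and 5 bound the prior mass of small balls from above and from below. Section 6 passes to the posterior, and section 7 discusses the scope of the results. Two technical lemmas are proved in the Appendix.

### 1.4 Notation

We write $\mu$ for Lebesgue measure on $D$, $\|\cdot\|$ for the norm of $L^2(D)$, and $\mathbb B(f,\varepsilon)$ for the closed $L^2$ ball. The Euclidean and operator norms are both written $|\cdot|$, and $|\cdot|_{\rm HS}$ is the Hilbert–Schmidt norm. A *unit cube* in $\mathbb R^m$ is a set $v+[0,1)^m$ with $v\in\mathbb Z^m$.

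The positive constants $c,C$ may change from line to line. In section 4 they depend only on the parameters $d,L,q,\alpha,\beta$ introduced below, and on a bound for the widths where one is assumed. Elsewhere they may also depend on the prior and on $\rho$.

## 2. Two Constructions

### 2.1 General Compositions

The lower bounds apply to the following family. Let $m_0=d$ and $m_L=1$, and let the hidden widths $m_1,\dots,m_{L-1}$ be arbitrary. Define $u_\ell:D\to\mathbb R^{m_\ell}$ by $u_0(x)=x$ and

$$
u_\ell(x)=F_\ell\big(\xi_\ell(u_{\ell-1}(x))\big),
\qquad
\xi_\ell(z)=b_\ell+T_\ell z+\sum_{r=1}^q\Gamma_{\ell r}\,g_{\ell r}(z).
\tag{1}
$$

Here $b_\ell$ is a vector, and $T_\ell$ and $\Gamma_{\ell r}$ are matrices.

**Assumptions 1.** The numbers $q\in\mathbb N$ and $\alpha\in(0,1]$ are fixed.

(i) The coordinates of the fields $g_{\ell r}:\mathbb R^{m_{\ell-1}}\to\mathbb R^{m_\ell}$ are mutually independent, continuous, centred Gaussian processes. Those of $g_{\ell r}$ have covariance $k_{\ell r}(z,z')=\varphi_{\ell r}(|A_{\ell r}(z-z')|^2)$ for a square matrix $A_{\ell r}$.

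(ii) Each $\varphi_{\ell r}$ is the Laplace transform of a probability measure on $[0,\infty)$, and $1-\varphi_{\ell r}(t)\le t^\alpha$ for $t\ge0$.

(iii) The map $F_\ell$ clips at most $q$ coordinates to $[-1,1]$ and leaves the others unchanged. It may be the identity.

By Schoenberg's theorem, the first condition in (ii) holds for every continuous isotropic correlation function that is valid in all dimensions. After rescaling $A_{\ell r}$, the second holds for the squared exponential, Matérn and rational quadratic kernels, with a suitable $\alpha$.

The case $q=1$ covers the usual model in which the units of a layer share one kernel. Larger $q$ covers additive kernels, and any fixed architecture with a separate kernel for each unit. The matrices $T_\ell$ allow residual connections and connections to the input.

Let $\theta$ collect the widths and all the other deterministic ingredients, and let $\Pi^\theta$ be the law of $u_L$. The *size* of $\theta$ is

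$$
B(\theta)=\max_{\ell,r}\{2,\ |b_\ell|,\ |T_\ell|,\ |A_{\ell r}|,\ |\Gamma_{\ell r}|_{\rm HS}\}.
$$

**Definition 2.** A prior $\Pi$, not depending on $n$, is *admissible of depth $L$* if

$$
\Pi\le C\int\Pi^\theta\,\mathsf H(d\theta)
\quad\text{and}\quad
\mathsf H(B(\theta)>t)\le Ce^{-t^c}\quad(t\ge0)
$$

for some hyperprior $\mathsf H$ and some $c,C>0$.

The first condition is an inequality of measures. It allows a deep Gaussian process to be conditioned on any event of positive probability, or reweighted by any bounded density.

### 2.2 Squared Exponential Layers

The upper bounds use a standard model. Fix a hidden width $m\ge\max(3,d+1)$ and a number $\lambda>0$, and let

$$
u_\ell(x)=g_\ell\big(A_\ell u_{\ell-1}(x)\big).
\tag{2}
$$

The coordinates of the $g_\ell$ are independent centred Gaussian processes with covariance $e^{-|z-z'|^2}$. The $A_\ell$ are diagonal, with independent exponential entries of rate $\lambda$. We write $\Pi_L^{\rm SE}$ for the law of $u_L$.

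Let $V$ be the number of unit cubes met by $A_\ell u_{\ell-1}(D)$, summed over $\ell=1,\dots,L$. For a fixed $\omega>0$, let $\Pi_L^{\rm pen}$ be the law of $u_L$ after reweighting by a density proportional to $e^{-\omega V}$. This penalty serves the same purpose as the conditioning used by Finocchio and Schmidt-Hieber (2023) and Bachoc and Lagnoux (2021). Since $V$ is finite, $\Pi_L^{\rm pen}\to\Pi_L^{\rm SE}$ in total variation as $\omega\to0$.

Both priors are admissible with $q=1$, and neither depends on $n$ or on the smoothness of the truth. By a *squared exponential posterior of depth $L$* we mean either the ordinary posterior for $\Pi_L^{\rm pen}$ or a tempered posterior for $\Pi_L^{\rm SE}$, with any fixed $\rho\in(0,1)$.

## 3. The Role of Depth

### 3.1 Self-Similar Functions

Let $d=1$ and $\beta>0$. Let $\mathcal W_\beta$ be the class of series $\sum_{j\ge0}c_j\cos(2^jx+\phi_j)$ with $|c_j|\le2^{-j\beta}$. It contains the Weierstrass function

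$$
W_\beta(x)=\sum_{j\ge0}2^{-j\beta}\cos(2^jx).
$$

**Theorem 3.** *Let $L\ge1$ and $\gamma_L=\beta L/(2\beta L+1)$.*

*(i) For every admissible prior of depth $L$ and every $\rho\in(0,1]$, there is $C$ such that the posterior does not contract at $W_\beta$ at rate $n^{-\gamma_L}(\log n)^{-C}$.*

*(ii) Every squared exponential posterior of depth $L$ contracts at rate $n^{-\gamma_L}(\log n)^C$, uniformly over $\mathcal W_\beta$, for some $C$. When $f_0=W_\beta$, its expected mass on*

$$
\big\{f:\ n^{-\gamma_L}(\log n)^{-C}\le\|f-W_\beta\|\le n^{-\gamma_L}(\log n)^{C}\big\}
$$

*tends to one.*

The exponents $\gamma_L$ increase strictly to the parametric value $1/2$. For $\beta=1/2$ they are $1/4,\ 1/3,\ 3/8,\ 2/5,\dots$.

### 3.2 Additive Functions

Let $\mathcal A_\beta$ be the class of functions $\sum_{j=1}^df_j(x_j)$ with Hölder norms $\|f_j\|_{C^\beta[0,1]}\le1$. Its minimax rate is $n^{-\beta/(2\beta+1)}$ in every dimension (see Stone, 1985).

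**Theorem 4.** *Let $d\ge1$ and $\beta>0$.*

*(i) There is $f_*\in\mathcal A_\beta$ with the following property. For every $L$, every admissible prior of depth $L$ with bounded widths, and every $\rho\in(0,1]$, there is $C$ such that the posterior does not contract at $f_*$ at rate*

$$
n^{-\beta/(2\beta+d/(qL))}(\log n)^{-C}.
$$

*(ii) Every squared exponential posterior of depth $L$ contracts uniformly over $\mathcal A_\beta$, for some $C$, at rate*

$$
n^{-\beta/(2\beta+\lceil d/L\rceil)}(\log n)^{C}.
$$

*In particular, with bounded widths and one kernel per layer, the minimax rate is attainable up to logarithms if and only if $L\ge d$.*

**Remark 5 (Depth and ergodicity).** Both theorems hold for every $\lambda$. In the model (2), the inequality $1-e^{-t}\le t$ gives, by the argument of Dunlop et al. (2018),

$$
\mathbb E|u_L(x)-u_L(x')|^2\le(4m/\lambda^2)^L|x-x'|^2 .
$$

Also $u_L(0)\sim N(0,1)$. If $\lambda^2>4m$, then $\Pi_L^{\rm SE}$ converges geometrically, in Wasserstein distance on $L^2(D)$, to the law of a random constant. The ratio of convergence can be made as small as we like. Even so, each further layer improves the exponent in Theorem 3. Contraction is governed by events of very small prior probability, which convergence in law does not control.

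## 4. Upper Bounds on Prior Mass

Throughout this section $\theta$ is fixed and $B(\theta)\le B$.

### 4.1 Inducing Points

Let $\mathcal N_\theta(P,R)$ be the set of maps $N=N_L\circ\dots\circ N_1$ whose layers have the following form, with the index $\ell$ suppressed on the right:

$$
N_\ell(z)=F\Big(b+Tz+\sum_{r=1}^q\Big[\sum_{j=1}^Pc_{rj}\,k_r(z,z_j)+e_r\sqrt{v_r(z)}\Big]\Big),
$$

$$
v_r(z)=v_r^0-\sum_{j,j'=1}^Pw_{rjj'}\,k_r(z,z_j)\,k_r(z,z_{j'}).
$$

We require the vectors $z_j,c_{rj},e_r$ and the scalars $v_r^0,w_{rjj'}$ to have norm at most $R$, and $1/R\le v_r\le2$ everywhere. Such a map has the form of a sparse deep Gaussian process with $P$ inducing points per layer and frozen noise variables (Salimbeni and Deisenroth, 2017).

**Theorem 6.** *There is $C_0=C_0(d,L,q,\alpha)\ge1$ with the following property. Let $f_0\in L^2(D)$, $P\in\mathbb N$, $\delta\in(0,1/2]$, $\kappa\in(0,1]$ and $R=(BP/\delta)^{C_0}$. If*

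$$
\mu\{|N-f_0|>\delta\}\ge\kappa\qquad\text{for all }N\in\mathcal N_\theta(P,R),
\tag{3}
$$

*then*

$$
\Pi^\theta\big(\mathbb B(f_0,\delta\sqrt\kappa/4)\big)\le4e^{-\kappa^2P/2}.
$$

The idea is to evaluate all the layers at $P$ random inputs, one input at a time. Given the earlier evaluations, the next is produced by a finite network, and so misses $f_0$ with probability at least $\kappa$. A sample close to $f_0$ must miss much less often. The principle is analogous to presampling for random oracles (Unruh, 2007).

**Proof.** *Step 1: noisy evaluations.* Let $X_1,\dots,X_P$ have law $\mu$, and let $\zeta^i_{\ell r}$ be standard Gaussian vectors. Take these independent of each other and of the fields. For $\tau\in(0,1)$ to be chosen, put $U_0^i=X_i$ and

$$
y^i_{\ell r}=g_{\ell r}(U^i_{\ell-1})+\tau\zeta^i_{\ell r},
\qquad
U^i_\ell=F_\ell\Big(b_\ell+T_\ell U^i_{\ell-1}+\sum_r\Gamma_{\ell r}y^i_{\ell r}\Big).
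$$

For $i=1,\dots,P$ in turn, reveal $X_i$ and then the $y^i_{\ell r}$ in lexicographic order of $(\ell,r)$. Let $\mathcal F_i$ be the $\sigma$-algebra generated by the first $i$ rounds.

Each field is evaluated at a point determined by variables already revealed. By induction, the coordinates of the fields remain conditionally independent Gaussian processes, with means and covariances given by the usual regression formulas.

Fix $i,\ell,r$, and put $z_j=U^j_{\ell-1}$ for $j<i$. Let $(w_{jj'})$ be the inverse of the matrix $(k_{\ell r}(z_j,z_{j'}))_{j,j'<i}+\tau^2I$, and let

$$
v(z)=1+\tau^2-\sum_{j,j'<i}w_{jj'}k_{\ell r}(z,z_j)k_{\ell r}(z,z_{j'})\in[\tau^2,2].
$$

The regression formulas give, at $z=U^i_{\ell-1}$,

$$
y^i_{\ell r}=\sum_{j,j'<i}k_{\ell r}(z,z_j)\,w_{jj'}\,y^{j'}_{\ell r}+\sqrt{v(z)}\,\chi^i_{\ell r},
$$

where $\chi^i_{\ell r}$ is standard Gaussian and independent of everything revealed before it. In particular, $\mathcal F_{i-1}$, $X_i$ and $\chi^i=(\chi^i_{\ell r})_{\ell,r}$ are mutually independent.

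It follows that $U^i_L=N^i(X_i)$, where $N^i$ is a network of the form above whose parameters depend only on $\mathcal F_{i-1}$ and $\chi^i$. Its coefficients in layer $\ell$ are

$$
c_{rj}=\sum_{j'<i}w_{jj'}\Gamma_{\ell r}y^{j'}_{\ell r}\quad(j<i),
\qquad e_r=\Gamma_{\ell r}\chi^i_{\ell r},
$$

and the parameters with $j\ge i$ are zero.

*Step 2: bounds that do not involve the widths.* A centred Gaussian vector $G$ with $\mathbb E|G|^2\le s^2$ satisfies $\mathbb Ee^{|G|^2/(4s^2)}\le\sqrt2$. Hence $\mathbb P(|G|>ts)\le\sqrt2e^{-t^2/4}$.

Put $\Delta^i_\ell=|U^i_\ell-u_\ell(X_i)|$. The points $U^i_{\ell-1}$ and $u_{\ell-1}(X_i)$ are jointly independent of $g_{\ell r}$. Take $t=C\sqrt P$ with $C$ large. By a union bound and Assumptions 1(ii), there is an event $\Omega$ of probability at least $1-e^{-P}$ on which, for all $i,\ell,r$,

$$
|\Gamma_{\ell r}y^i_{\ell r}|\le\sqrt2\,tB,\qquad
|\Gamma_{\ell r}\zeta^i_{\ell r}|\le tB,\qquad
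|\Gamma_{\ell r}\chi^i_{\ell r}|\le tB,
$$

$$
\big|\Gamma_{\ell r}\big(g_{\ell r}(U^i_{\ell-1})-g_{\ell r}(u_{\ell-1}(X_i))\big)\big|\le\sqrt2\,tB\,(B\Delta^i_{\ell-1})^\alpha .
$$

Let $Q=4qtB^2$. Since $F_\ell$ is 1-Lipschitz, on $\Omega$ we have $\Delta^i_\ell\le Q\max(\Delta^i_{\ell-1},\tau)^\alpha$ whenever $\Delta^i_{\ell-1}\le1$. Choose $\tau$ so that $Q^L\tau^{\alpha^L}=\delta/2$. Induction then gives

$$
\Delta^i_\ell\le Q^\ell\tau^{\alpha^\ell}\le\delta/2.
$$

We also have $|w_{jj'}|\le\tau^{-2}\le(BP/\delta)^C$. On $\Omega$, the points $U^i_\ell$ and the coefficients $c_{rj},e_r$ obey bounds of the same form. So if $C_0$ is large enough, then on $\Omega$ the parameters of every $N^i$ satisfy the bounds defining $\mathcal N_\theta(P,R)$.

*Step 3: counting successes.* Let $I_i$ be the indicator that the parameters of $N^i$ satisfy these bounds and that $|N^i(X_i)-f_0(X_i)|\le\delta$. It is $\mathcal F_i$-measurable. Conditioning on $\mathcal F_{i-1}$ and $\chi^i$, and using (3), gives $\mathbb E(I_i\mid\mathcal F_{i-1})\le1-\kappa$. By the Azuma–Hoeffding inequality,

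$$
\mathbb P\Big(\sum_iI_i\ge(1-\kappa/2)P\Big)\le e^{-\kappa^2P/2}.
$$

Let $E=\{\|u_L-f_0\|\le\delta\sqrt\kappa/4\}$. On $E$, the set $\{|u_L-f_0|>\delta/2\}$ has measure at most $\kappa/4$. Given fields in $E$, Markov's inequality shows that with probability at least $1/2$ this set contains at most $\kappa P/2$ of the $X_i$. If $\Omega$ also occurs, then $I_i=1$ for all the other indices. Therefore

$$
\tfrac12\mathbb P(E)\le e^{-P}+e^{-\kappa^2P/2}.\qquad\blacksquare
$$

### 4.2 Polynomial Pieces

We verify (3) by means of three lemmas. The first shows that a network is close to a function with few polynomial pieces. The other two show that our targets are not.

Say that $p:D\to\mathbb R$ has *type $(J,\nu)$* if $D$ can be partitioned into at most $J$ cells such that:

- each cell is defined within $D$ by at most $\nu$ polynomial inequalities, strict or not, of degree at most $\nu$;
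- on each cell, $p$ is a polynomial of degree at most $\nu$.

**Lemma 7.** *Let $P,\delta,R$ be as in Theorem 6, let $\Lambda=\log R$, and let $N\in\mathcal N_\theta(P,R)$.*

*(i) If $d=1$, then $N$ is uniformly within $\delta$ of a function of type $(P^L\Lambda^C,\Lambda^C)$, where $C$ does not depend on the widths.*

*(ii) For any $d$, if the widths are at most $m$, then $N$ is uniformly within $\delta$ of a function of type $(P^{qL}\Lambda^C,\Lambda^C)$, where $C$ may depend on $m$.*

**Proof.** *Stability.* By the Cauchy–Schwarz inequality, each kernel satisfies

$$
|k(z,z_j)-k(z',z_j)|\le\sqrt{2-2k(z,z')}\le\sqrt2\,(B|z-z'|)^\alpha.
$$

Since $v_r\ge1/R$, we obtain $|N_\ell(z)-N_\ell(z')|\le R^C|z-z'|^\alpha$ for $|z-z'|\le1$. Also $|N_\ell(z)|\le R^C(1+|z|)$.

Hence there is $C_1$ such that the following holds. If $|\tilde N_\ell-N_\ell|\le R^{-C_1}$ on the ball $\mathcal B$ of radius $R^{C_1}$ for each $\ell$, then $\tilde N_L\circ\dots\circ\tilde N_1$ is within $\delta$ of $N$ on $D$, and all its intermediate values lie in $\mathcal B$.

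We construct $\tilde N_\ell$ by approximating every function $k_r(\cdot,z_j)$, and the square root on $[1/(2R),4]$, to accuracy $\eta=R^{-C_2}$. For $C_2$ large, the resulting approximations $\tilde v_r$ of $v_r$ lie in $[1/(2R),4]$, and $\tilde N_\ell$ has the required accuracy.

*Local approximations.* Each $\varphi_{\ell r}$ is analytic and bounded by one in the right half-plane. Its Taylor polynomial of degree $\nu$ at $3t/2$ therefore has error at most $3^{-\nu}$ on $[t,2t]$, for every $t>0$. On $[0,t_0]$, with $t_0=\eta^{1/\alpha}$, the constant one has error at most $\eta$. The Taylor argument also applies to the square root on $[t,2t]$ for $t\le4$, with error at most $4\cdot3^{-\nu}$.

For $z\in\mathcal B$ the arguments of $\varphi_{\ell r}$ are at most $R^C$. So each of these scalar functions can be replaced, on the relevant range, by a piecewise polynomial with $O(\Lambda)$ pieces of degree $O(\Lambda)$.

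*Proof of (i).* We count pieces as in Telgarsky (2016). Suppose that on some interval the input $z(x)$ to $\tilde N_\ell$ is a polynomial curve of degree at most $\Lambda^C$. Whatever the width, the $qP$ functions $|A_r(z(x)-z_j)|^2$ are scalar polynomials. Each is constant or meets each of the $O(\Lambda)$ breakpoints at most $\Lambda^C$ times.

After cutting the interval into $P\Lambda^C$ subintervals, all the approximate kernels and all the $\tilde v_r$ are polynomials in $x$ of degree at most $\Lambda^C$. The $q$ square roots, and then the at most $q$ clippings, cut each subinterval into at most $\Lambda^C$ more. Thus a layer multiplies the number of intervals by at most $P\Lambda^C$, and the degree remains at most a power of $\Lambda$. Induction on $\ell$ proves (i).

*Proof of (ii).* Fix $\ell$ and $r$, and start from a half-open cube of side $R^C$ containing $A_r\mathcal B$. Repeatedly split into its dyadic children any cube whose diameter exceeds $\sqrt{t_0}/4$ and whose distance from some $A_rz_j$ is less than three times its diameter. There are $O(\Lambda)$ scales, and at each scale $O(P)$ cubes are split. This leaves $O(P\Lambda)$ cubes.

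Let $A_rz$ range over one final cube, and fix $j$. Then $|A_r(z-z_j)|^2$ stays in $[0,t_0]$ or in a single interval $[t,2t]$. On this cube, all $P$ functions $k_r(\cdot,z_j)$ can therefore be replaced simultaneously by polynomials of degree $O(\Lambda)$.

Now specify, for each $r$, the cube containing $A_rz$ and the dyadic interval containing $\tilde v_r(z)$. Specify also which coordinates are clipped, and on which side. This partitions $\mathcal B$ into at most $P^q\Lambda^C$ sets. Each is defined by $O(1)$ polynomial inequalities of degree $O(\Lambda^2)$, and on each $\tilde N_\ell$ is a polynomial of degree $O(\Lambda^2)$. Partitioning $D$ according to the sequence of sets visited in the $L$ layers proves (ii). $\blacksquare$

**Lemma 8.** *Let $d=1$. There are $c,\kappa>0$ such that, for all small $\delta$, every $p$ of type $(J,\nu)$ with $J\nu^3\le c\,\delta^{-1/\beta}$ satisfies $\mu\{|p-W_\beta|>2\delta\}\ge\kappa$.*

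**Proof.** By dominated convergence we can fix an even integer $r>\beta$ with

$$
\sum_{j\ge1}2^{j\beta}\sin^r(\pi2^{-j-1})\le1/4.
$$

Let $K$ be the largest integer with $2^{-K\beta}>8\delta$, and put $h=\pi2^{-K}$. Let $\nabla_h^r$ be the $r$th forward difference with step $h$. It multiplies $e^{i2^jx}$ by $(e^{i2^jh}-1)^r$. This factor is zero for $j>K$, equals $2^r$ for $j=K$, and has modulus $2^r\sin^r(\pi2^{j-K-1})$ for $j<K$. Hence

$$
\big|\nabla_h^rW_\beta(x)-2^{r-K\beta}\cos(2^Kx)\big|\le2^{r-K\beta}/4 .
\tag{4}
$$

For small $\delta$ we have $rh\le1/2$. The function $p$ is piecewise polynomial on $O(J\nu^2)$ intervals. So $[0,1/2]$ can be cut at $O(J\nu^3)$ points into open intervals on each of which $\nabla_h^rp$ is everywhere nonnegative or everywhere nonpositive.

Divide $[0,1/2]$ into periods of $\cos(2^Kx)$, discarding a remainder. If $c$ and $\delta$ are small, the periods containing no cut have total length at least $1/5$. On one third of each such period, the cosine has modulus at least $1/2$ and sign opposite to that of $\nabla_h^rp$. There (4) gives

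$$
|\nabla_h^r(W_\beta-p)(x)|\ge2^{r-K\beta}/4.
$$

For each such $x$, some $j\in\{0,\dots,r\}$ satisfies $|(W_\beta-p)(x+jh)|\ge2^{-K\beta}/4>2\delta$. The claim follows with $\kappa=1/(15(r+1))$. $\blacksquare$

**Lemma 9.** *There are $f_*\in\mathcal A_\beta$ and $C,\kappa>0$ such that, for all small $\delta$, every $p$ of type $(J,\nu)$ with $J(\nu\log(1/\delta))^C\le\delta^{-d/\beta}$ satisfies $\mu\{|p-f_*|>2\delta\}\ge\kappa$.*

The proof is a counting argument in the spirit of cell-probe lower bounds (Siegel, 2004). One cell and one polynomial have too few degrees of freedom to predict many independent signs.

**Proof.** Let $\psi$ be smooth, supported in $(0,1)$ and equal to one on $[1/4,3/4]$. With independent uniform signs $s_{jKv}$, put

$$
f_*(x)=\sum_{j=1}^d\sum_{K\ge1}\sum_{v=0}^{2^K-1}s_{jKv}\,a_K\,\psi(2^Kx_j-v),
\qquad a_K=c\,K^{-2}2^{-K\beta}.
$$

For small $c$, every choice of signs gives $f_*\in\mathcal A_\beta$.

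Fix integers $K,\nu\ge1$. Put $M=2^K$ and $H=C_1\nu^{d+2}K$, with $C_1$ to be chosen. For $y\in[1/4,3/4]^d$, let $\mathcal G_y$ be the grid $M^{-1}(y+\{0,\dots,M-1\}^d)$. Call $y$ *bad* if there are a set $G\subseteq\mathcal G_y$ and a polynomial $p$ of degree at most $\nu$ such that:

- $G$ is cut out of $\mathcal G_y$ by $\nu$ polynomial inequalities of degree at most $\nu$;
- $G$ has $g\ge2H^d$ points;
- fewer than $g/(8d)$ of these points are *errors*, meaning points where $|p-f_*|\ge a_K$.

*A fixed $y$ is unlikely to be bad.* Call a point of $G$ *light in direction $j$* if fewer than $g/H$ points of $G$ share its $j$th coordinate. Points that are not light in direction $j$ have at most $H$ different $j$th coordinates. So at most $H^d\le g/2$ points are light in no direction, and for some $j$ at least $g/(2d)$ points are light in direction $j$.

Fix $j$, and condition on all the signs except $(s_{jKv})_v$. At a grid point with $x_j=(v+y_j)/M$ we then have $f_*(x)=f^\circ(x)+a_Ks_{jKv}$, where $f^\circ$ is known.

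Consider a fixed pair $(G,p)$ with at least $g/(2d)$ points light in direction $j$. At each point, at least one of the two signs produces an error. The number of errors among the light points therefore has mean at least $g/(4d)$. It is a sum over $v$ of independent variables with ranges $[0,g_v]$, where $g_v\le g/H$ and $\sum_vg_v\le g$. By Hoeffding's inequality, it is less than $g/(8d)$ with probability at most $e^{-H/(32d^2)}$.

This event depends on $(G,p)$ only through $G$ and the signs of $p-f^\circ$ and $p-f^\circ\pm2a_K$ on the grid. Apart from the choice of strict inequalities, these data are determined by the signs of at most $(\nu+3)M^d$ affine functions of at most $(\nu+1)^{d+1}$ polynomial coefficients. Any $n'$ affine functions on $\mathbb R^{k}$ have at most $(2n'+1)^{k}$ sign patterns. So the number of distinct events is at most

$$
2^\nu\big(2(\nu+3)M^d+1\big)^{(\nu+1)^{d+1}}\le\exp(C\nu^{d+2}K).
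$$

Choosing $C_1$ large and summing over $j$ gives $\mathbb P(y\text{ is bad})\le d\,e^{-\nu K}$.

*Choice of the signs.* Being bad is a semialgebraic condition on $y$ and the values of $f_*$ on $\mathcal G_y$, so it is jointly measurable. By Fubini's theorem and Markov's inequality, the bad $y$ fill more than half of $[1/4,3/4]^d$ with probability at most $2de^{-\nu K}$. This is summable over $(\nu,K)$. By the Borel–Cantelli lemma we can fix the signs so that, for all large $K$ and all $\nu$, at least half of the $y$ are not bad.

*Conclusion.* Let $K$ be the largest integer with $a_K>2\delta$, and let $p$ be as in the statement. If $C$ is large, the hypothesis on $J$ implies $4JH^d\le M^d$.

Take $y$ not bad. The cells containing fewer than $2H^d$ points of $\mathcal G_y$ account for at most half of the grid. In every other cell, at least a fraction $1/(8d)$ of the grid points are errors. Integrating over $y$ proves the claim with $\kappa=2^{-d}/(32d)$. $\blacksquare$

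### 4.3 Small Balls

**Proposition 10.** *Let $f_0=W_\beta$ and $\sigma=1/(\beta L)$. Alternatively, let $f_0=f_*$ and $\sigma=d/(\beta qL)$, and suppose that the widths are at most $m$. There are $\varepsilon_0,C>0$ such that, for $\varepsilon<\varepsilon_0$ and all $\theta$ with $B(\theta)\le B$,*

$$
\Pi^\theta\big(\mathbb B(f_0,\varepsilon)\big)\le4\exp\Big(-\frac{\varepsilon^{-\sigma}}{\log^C(B/\varepsilon)}\Big).
$$

**Proof.** Take $\kappa$ from Lemma 8 or Lemma 9. Put $\delta=4\varepsilon/\sqrt\kappa$ and $P=\lfloor\varepsilon^{-\sigma}/\log^{C'}(B/\varepsilon)\rfloor$. If $P=0$, the asserted bound exceeds one as soon as $C\ge C'$.

Otherwise $\log R\le C\log(B/\varepsilon)$, with a constant independent of $C'$. For $C'$ large, the approximations given by Lemma 7 satisfy the hypothesis of Lemma 8 or Lemma 9. By the triangle inequality, (3) holds, and Theorem 6 gives the result. $\blacksquare$

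## 5. Lower Bounds on Prior Mass

**Proposition 11.** *Let $f_0\in\mathcal W_\beta$ and $\sigma=1/(\beta L)$, or let $f_0\in\mathcal A_\beta$ and $\sigma=\lceil d/L\rceil/\beta$. Let $\Pi$ be $\Pi_L^{\rm SE}$ or $\Pi_L^{\rm pen}$. Then, for small $\varepsilon$ and uniformly in $f_0$,*

$$
\Pi(\|f-f_0\|_\infty\le\varepsilon)\ge\exp\big(-\varepsilon^{-\sigma}\log^C(1/\varepsilon)\big).
$$

We give two lemmas first. One supplies functions of small norm, and is proved in the Appendix. The other shows that a layer pays only for the unit cubes that its input visits.

Let $\mathcal H_m$ be the reproducing kernel Hilbert space of $e^{-|z-z'|^2}$ on $\mathbb R^m$. It is the $m$-fold tensor product of $\mathcal H_1$, so norms multiply for products of functions of disjoint sets of variables. Each $h\in\mathcal H_m$ has Lipschitz constant at most $\sqrt2\|h\|_{\mathcal H_m}$.

**Lemma 12.** *Fix $c_0\ge1$. Let $a\ge1$ and $\eta\in(0,1/2)$, and let $G$ be a real trigonometric polynomial of degree at most $a$ with $|G|\le c_0$.*

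*(i) There is $h\in\mathcal H_1$ with $|h(ax)-G(x)|\le\eta$ for $|x|\le c_0$ and $\|h\|_{\mathcal H_1}^2\le Ca\log^2(a/\eta)$. The same holds for $G(x)=x$.*

*(ii) If $a$ exceeds an absolute constant, there is $h\in\mathcal H_2$ with $h(a\cos\vartheta,a\sin\vartheta)=G(\vartheta)$ for all $\vartheta$ and $\|h\|_{\mathcal H_2}^2\le Ca$.*

**Lemma 13.** *Let $S$ exceed a constant depending on $m$, and let $0<\eta\le S^{-3L}$. Let $w_\ell:D\to\mathbb R^{m_\ell}$ satisfy $w_0(x)=x$ and $|w_\ell|\le S$. Suppose that for each $\ell=1,\dots,L$ there are:*

- *a diagonal matrix $A_\ell^*$ with diagonal entries in $[1,S]$ such that $A_\ell^*w_{\ell-1}(D)$ meets at most $S$ unit cubes;*
- *a map $h_\ell$, whose coordinates have squared norm at most $S$ in $\mathcal H_{m_{\ell-1}}$, such that $|h_\ell(A_\ell^*w_{\ell-1})-w_\ell|\le\eta$ on $D$.*

*Then, in the model (2),*

$$
\mathbb P\big(\|u_L-w_L\|_\infty\le S^{2L}\eta,\ V\le3^mLS\big)\ge\exp\big(-CS\log^{m+1}(1/\eta)\big).
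$$

**Proof.** Let $E_\ell$ be the union of the unit cubes met by $A_\ell^*w_{\ell-1}(D)$ and their neighbours. It consists of at most $3^mS$ cubes. We use three known facts about a scalar field $g$ with covariance $e^{-|z-z'|^2}$ in dimension at most $m$.

- On a single unit cube, $\mathbb P(\sup|g|\le\eta)\ge\exp(-C\log^{m+1}(1/\eta))$ for small $\eta$ (van der Vaart and van Zanten, 2009, Lemma 4.6).
- The probability of an intersection of symmetric convex events is at least the product of their probabilities (Royen, 2014).
- For $h$ in the reproducing kernel Hilbert space $\mathcal H$ and a symmetric set $\mathcal K$, the Cameron–Martin formula gives $\mathbb P(g-h\in\mathcal K)\ge e^{-\|h\|_{\mathcal H}^2/2}\,\mathbb P(g\in\mathcal K)$.

Together they show that, with probability at least $\exp(-CS\log^{m+1}(1/\eta))$, every coordinate of $g_\ell-h_\ell$ is bounded by $\eta$ on $E_\ell$, for all $\ell$. Independently, $|A_\ell-A_\ell^*|\le\eta$ for all $\ell$ with probability at least $(c\eta e^{-\lambda S})^{mL}$.

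Suppose that both events occur, and put $\Delta_\ell=\sup_D|u_\ell-w_\ell|$, so that $\Delta_0=0$. If $\Delta_{\ell-1}\le S^{2\ell-2}\eta$, then

$$
|A_\ell u_{\ell-1}-A_\ell^*w_{\ell-1}|\le(S+1)\Delta_{\ell-1}+S\eta<1.
$$

So $A_\ell u_{\ell-1}(D)\subseteq E_\ell$, and

$$
\Delta_\ell\le(\sqrt m+1)\eta+\sqrt{2mS}\,\big((S+1)\Delta_{\ell-1}+S\eta\big)\le S^{2\ell}\eta .
$$

Induction gives both the error bound and the bound on $V$. $\blacksquare$

**Proof of Proposition 11.** Put $\eta=\varepsilon^{1+3L(\sigma+1)}$ and $S=\varepsilon^{-\sigma}\log^{2m+1}(1/\varepsilon)$. For small $\varepsilon$ we have $\eta\le\varepsilon S^{-3L}$.

It suffices to verify the hypotheses of Lemma 13 with $\|w_L-f_0\|_\infty\le\varepsilon/2$. Indeed, the lemma then gives the claim for $\Pi_L^{\rm SE}$. Its bound on $V$ shows that passing to $\Pi_L^{\rm pen}$ costs at most a factor $e^{-CS}$.

*The class $\mathcal W_\beta$.* Choose $a=2^K$ of order $\varepsilon^{-1/(\beta L)}$ so that the terms of the series with $j\ge LK$ sum to at most $\varepsilon/2$ in modulus. Let $s_\ell$ be the sum of the terms with $j<\ell K$. Then

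$$
s_\ell(x)=s_{\ell-1}(x)+G_\ell(a^{\ell-1}x),
$$

where $G_\ell$ is a trigonometric polynomial of degree less than $a$. The $G_\ell$ and $s_\ell$ are bounded by a constant. Put $w_L=s_L$ and

$$
w_\ell(x)=\big(\cos(a^\ell x),\ \sin(a^\ell x),\ s_\ell(x),\ 0,\dots,0\big),\qquad1\le\ell<L.
$$

The coordinates of $w_1$ are trigonometric polynomials of degree at most $a$. So we take $A_1^*=a$ and obtain $h_1$ from Lemma 12(i).

For $\ell\ge2$ take $A_\ell^*=\operatorname{diag}(a,a,1,\dots,1)$. Writing $\vartheta=a^{\ell-1}x$ and $s=s_{\ell-1}(x)$, the input to layer $\ell$ is $(a\cos\vartheta,a\sin\vartheta,s,0,\dots,0)$. It lies on a cylinder of radius $a$ and bounded height, which meets $O(a)$ unit cubes.

The required nonzero outputs are among $\cos a\vartheta$, $\sin a\vartheta$ and $s+G_\ell(\vartheta)$. Each is a sum of at most two products of a trigonometric polynomial in $\vartheta$ with $1$ or $s$. Use Lemma 12(ii) in the first two coordinates. In each remaining coordinate use Lemma 12(i), with scale one and accuracy $c\eta$, for the constant one or the identity. The resulting $h_\ell$ has error at most $\eta$, and its coordinates have squared norm at most $Ca\log^{2m}(1/\varepsilon)\le S$.

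*The class $\mathcal A_\beta$.* Extend each $f_j$ to a $2\pi$-periodic function of comparable Hölder norm. By Jackson's theorem there are uniformly bounded trigonometric polynomials $G_j$ of degree at most $a=C\varepsilon^{-1/\beta}$ with $\|G_j-f_j\|_\infty\le\varepsilon/(2d)$.

Partition $\{1,\dots,d\}$ into blocks $I_1,\dots,I_L$, possibly empty, of size at most $k=\lceil d/L\rceil$. Put $s_0=0$ and

$$
s_\ell(x)=s_{\ell-1}(x)+\sum_{j\in I_\ell}G_j(x_j).
$$

Take $w_L=s_L$ and $w_\ell=(x,s_\ell,0,\dots,0)$ for $1\le\ell<L$. Let $A_\ell^*$ have diagonal entry $a$ in the coordinates of $I_\ell$ and one elsewhere. Then $A_\ell^*w_{\ell-1}(D)$ meets $O(a^k)$ unit cubes.

Each coordinate of $w_\ell$ is a sum of at most $d+1$ functions of single coordinates of $w_{\ell-1}$. Approximate each summand by a product of functions from Lemma 12(i), using the constant one in the other coordinates. This gives $h_\ell$ with error at most $\eta$ and squared norms at most $Ca^k\log^{2m}(1/\varepsilon)\le S$. $\blacksquare$

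## 6. Application to Regression

We now use the standard prior mass and testing arguments (Ghosal and van der Vaart, 2017), in their versions for lower bounds (Castillo, 2008) and for tempered posteriors (Bhattacharya et al., 2019). Write $\Psi(r)=-\log\Pi(\mathbb B(f_0,r))$.

**Lemma 14.** *Let $\Psi(r)<\infty$ and $\rho\in(0,1]$. With probability at least $1-e^{-nr^2/8}$, we have $\int\mathcal L_n^\rho\,d\Pi\ge e^{-nr^2-\Psi(r)}$. Consequently, for every Borel set $E$,*

$$
\mathbb E\,\Pi_\rho(E\mid Y)\le e^{-nr^2/8}+e^{nr^2+\Psi(r)}\int_Ee^{-\rho(1-\rho)n\|f-f_0\|^2/2}\,\Pi(df).
\tag{5}
$$

**Proof.** Let $\bar f$ be the mean of $\Pi$ conditioned on $\mathbb B(f_0,r)$. By Jensen's inequality,

$$
\log\int\mathcal L_n^\rho\,d\Pi\ge-\Psi(r)+\rho\sqrt n\int(\bar f-f_0)\,dZ-\rho nr^2/2.
$$

The variable $\sqrt n\int(\bar f-f_0)\,dZ$ is centred Gaussian with variance at most $nr^2$. It is below $-nr^2/2$ with probability at most $e^{-nr^2/8}$. This proves the first claim. The second follows because the integrand in (5) equals $\mathbb E\,\mathcal L_n^\rho(f)$. $\blacksquare$

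The next lemma is the reason for the penalty. It is proved in the Appendix.

**Lemma 15.** *For large $n$ and $1\le S\le n$, there is a union of at most $\exp(CS\log^{m+1}n)$ balls of radius $1/n$ in the uniform norm whose complement has $\Pi_L^{\rm pen}$-probability at most $Ce^{-cS}$.*

**Proof of Theorems 3(i) and 4(i).** Take $f_0$ and $\sigma$ as in Proposition 10. The exponent asserted in each theorem is $1/(2+\sigma)$. Apply the proposition with $B=\varepsilon^{-\sigma/c}$, where $c$ is the constant in Definition 2. The hyperprior gives mass at most $C\exp(-\varepsilon^{-\sigma})$ to larger sizes. Hence, for small $\varepsilon$,

$$
\Psi(\varepsilon)\ge\varepsilon^{-\sigma}/\log^C(1/\varepsilon).
\tag{6}
$$

Suppose that the posterior contracts at rate $\varepsilon_n=n^{-1/(2+\sigma)}(\log n)^{-b}$. Then $\Psi(\varepsilon_n)$ is finite for large $n$. For large $n=2^j$, apply (5) with $r=\varepsilon_{n/2}$ and $E=\mathbb B(f_0,\varepsilon_n)$. The left side tends to one and $nr^2\to\infty$, so

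$$
\Psi(\varepsilon_n)\le\Psi(\varepsilon_{n/2})+n\varepsilon_{n/2}^2+\log2 .
$$

The numbers $n\varepsilon_n^2$ eventually grow geometrically in $j$. Summing over $j$ gives

$$
\Psi(\varepsilon_n)=O(n\varepsilon_n^2)=O\big(\varepsilon_n^{-\sigma}(\log n)^{-b(2+\sigma)}\big).
$$

For large $b$ this contradicts (6). $\blacksquare$

**Proof of Theorems 3(ii) and 4(ii).** Take $\sigma$ as in Proposition 11. For a suitable $C$, the sequence $r_n=n^{-1/(2+\sigma)}(\log n)^C$ satisfies $\Psi(r_n)\le nr_n^2$ for large $n$, uniformly over the class. Put $\bar r_n=r_n(\log n)^{m+1}$ and $E_n=\{\|f-f_0\|>\bar r_n\}$.

For $\rho<1$, inequality (5) with $r=r_n$ shows directly that $\mathbb E\,\Pi_\rho(E_n\mid Y)\to0$.

For $\rho=1$ and $\Pi=\Pi_L^{\rm pen}$, apply Lemma 15 with $S$ a large multiple of $nr_n^2$. The union of balls then misses prior mass at most $e^{-3nr_n^2}$. In each ball that meets $E_n$, choose a point $f_j\in E_n$. Let $\mathcal T$ be the event that, for some $j$,

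$$
\int(f_j-f_0)(dY-f_0\,dx)>\tfrac12\|f_j-f_0\|^2.
$$

Under $f_0$, the probability of $\mathcal T$ is at most $\exp(Cnr_n^2\log^{m+1}n-n\bar r_n^2/8)$, which tends to zero.

If $f$ is in the same ball as $f_j$, then $\|f-f_j\|\le2/n\le\bar r_n/4$. So $\mathbb E[\mathbf 1_{\mathcal T^c}\mathcal L_n(f)]$, which is the probability of $\mathcal T^c$ under $f$, is at most $e^{-n\bar r_n^2/32}$. By the first part of Lemma 14,

$$
\mathbb E\,\Pi_1(E_n\mid Y)\le\mathbb P(\mathcal T)+e^{-nr_n^2/8}+e^{2nr_n^2}\big(e^{-3nr_n^2}+e^{-n\bar r_n^2/32}\big)\to0 .
$$

All these bounds are uniform in $f_0$.

Finally, let $f_0=W_\beta$. Both priors are admissible, so (6) holds. For large $b$, the sequence $\varepsilon_n=n^{-\gamma_L}(\log n)^{-b}$ therefore satisfies $\Psi(\varepsilon_n)\ge3nr_n^2$ for large $n$. Inequality (5) with $r=r_n$ shows that the expected posterior mass of $\mathbb B(W_\beta,\varepsilon_n)$ tends to zero. $\blacksquare$

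**Remark 16 (Heavy-tailed hyperpriors).** Suppose only that $\mathsf H(B(\theta)>t)\le Ct^{-c}$. This covers the deep horseshoe prior of Castillo and Randrianarisoa (2024) with fixed architecture and scale parameters. In Proposition 10 take $\log B=\varepsilon^{-\sigma'}$, where $\sigma'=\sigma/(C+1)$ and $C$ is the exponent in that proposition. This gives $\Psi(\varepsilon)\ge c\,\varepsilon^{-\sigma'}$ at $W_\beta$. The argument following (6) then bounds the contraction exponent by $1/(2+\sigma')<1/2$. Since $\gamma_L\to1/2$, every such prior of fixed depth is polynomially outperformed by a sufficiently deep squared exponential posterior.

## 7. Conclusions and Discussion

### 7.1 Comparison of Depth and Width

At a cost of about $S$ in negative log prior probability, a kernel can control about $S$ regions of its input. The costs of successive layers add, while the numbers of regions multiply. Depth $L$ therefore resolves about $S^L$ regions, which accounts for the exponents in both theorems.

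For the Weierstrass function, neither width nor any fixed number of extra kernels compensates for a missing layer. The gain $\gamma_{L+1}-\gamma_L$ is positive but of order $L^{-2}$. This is consistent with the diminishing returns that Dunlop et al. (2018) observed, on other targets.

For additive functions, the lower bound involves the total number $qL$ of kernels. Giving each unit its own length scales can replace depth here, as in the priors of Castillo and Randrianarisoa (2024). Sharing one kernel across each layer has a polynomial statistical cost whenever $L<d$.

### 7.2 Summary and Future Work

We have determined the optimal contraction exponent at every depth for one explicit function, and the depth needed for minimax estimation of additive models. Some restriction on the kernels is necessary for the first result, because the rank-one kernel $W_\beta(x)W_\beta(x')$ learns $W_\beta$ in one layer.

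The following questions remain open.

- For the unpenalized prior $\Pi_L^{\rm SE}$, our lower bounds cover the ordinary posterior, but our upper bounds require $\rho<1$.
- The lower bounds concern contraction of the posterior distribution under a prior that does not depend on $n$. They do not bound the risk of the posterior mean. For hyperparameters that grow polynomially with $n$, Proposition 10 still rules out the prior mass condition at any better exponent, but we do not deduce a lower bound on contraction.
- For $q=1$, the two exponents in Theorem 4 differ when $L<d$ and $L$ does not divide $d$.
- We have treated compositions only. The corresponding exponents for the covariance function and covariance operator constructions of Dunlop et al. (2018) are not addressed here.

## Appendix

**Proof of Lemma 12.** Write $G(x)=\sum_{|j|\le a}\hat G_je^{ijx}$, so that $\sum_j|\hat G_j|^2\le c_0^2$.

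(i) Let $\phi$ be the density of $N(0,1/4)$. Since $e^{-t^2}=\sqrt\pi\,(\phi*\phi)(t)$, every $w\in L^2(\mathbb R)$ satisfies $\phi*w\in\mathcal H_1$ and

$$
\|\phi*w\|_{\mathcal H_1}^2\le\pi^{-1/2}\|w\|_{L^2(\mathbb R)}^2.
$$

Put $\tilde G(t)=\sum_j\hat G_je^{j^2/(8a^2)}e^{ijt/a}$. In the case $G(x)=x$, put $\tilde G(t)=t/a$. In both cases $(\phi*\tilde G)(t)=G(t/a)$. In the trigonometric case, $|\tilde G|\le C\sqrt a$, and the mean square of $\tilde G$ over its period $2\pi a$ is at most $C$.

Let $w$ be the restriction of $\tilde G$ to $|t|\le c_0a+T$, where $T=C\sqrt{\log(a/\eta)}$ with $C$ large, and put $h=\phi*w$. For $|t|\le c_0a$,

$$
|h(t)-G(t/a)|\le\int_{|s|>T}|\tilde G(t-s)|\,\phi(s)\,ds\le C\sqrt a\,e^{-T^2}\le\eta.
$$

In both cases $\|w\|_{L^2(\mathbb R)}^2\le CaT^3\le Ca\log^2(a/\eta)$.

(ii) On the circle of radius $a$, the kernel is

$$
\exp\big(-4a^2\sin^2((\vartheta-\vartheta')/2)\big)=\sum_{j\in\mathbb Z}p_je^{ij(\vartheta-\vartheta')},
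$$

where

$$
ap_j=\frac1{2\pi}\int_{-\pi a}^{\pi a}e^{-4a^2\sin^2(t/(2a))}\cos(jt/a)\,dt.
$$

The exponential factor is at most $e^{-4t^2/\pi^2}$, and it tends to $e^{-t^2}$ as $a\to\infty$. By dominated convergence, $ap_j-(2\sqrt\pi)^{-1}e^{-j^2/(4a^2)}\to0$ uniformly in $j$. So $p_j\ge c/a$ for $|j|\le a$, once $a$ is large.

The squared norm of $G$ in the space of the restricted kernel is therefore $\sum_j|\hat G_j|^2/p_j\le Ca$. Every element of that space extends to an element of $\mathcal H_2$ with the same norm (Aronszajn, 1950). $\blacksquare$

**Proof of Lemma 15.** For multi-indices $j$ of order $|j|$, put $e_j(y)=(2^{|j|}/j!)^{1/2}y^je^{-|y|^2}$. Then $\sum_je_j(y)e_j(y')=e^{-|y-y'|^2}$, and the $C^1$ norm of $e_j$ on the cube $[0,1]^{m_{\ell-1}}$ is at most $C4^{-|j|}$.

By stationarity, each coordinate $g$ of each field $g_\ell$ has, on the unit cube with corner $v$, an expansion

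$$
g(v+y)=\sum_j\zeta_{v,j}\,e_j(y),
$$

in which every $\zeta_{v,j}$ is standard Gaussian. Let $\Omega$ be the event that:

- $V\le S$;
- all entries of all the $A_\ell$ are at most $n$;
- $|\zeta_{v,j}|\le n(1+|v|+|j|)$ for all $g$, $v$ and $j$.

The penalized law has density at most $Ce^{-\omega V}$ with respect to the unpenalized one. It therefore gives $\Omega^c$ probability at most

$$
C\big(e^{-\omega S}+e^{-\lambda n}+e^{-n^2/2}\big)\le Ce^{-cS}.
$$

On $\Omega$ we have $|g(z)|+|\nabla g(z)|\le Cn(1+|z|)$. By induction, all the $u_\ell$ and $A_\ell u_{\ell-1}$ take values in a ball of radius $n^C$. On that ball the fields have Lipschitz constants bounded by a power of $n$.

Encode a realization in $\Omega$ by the following data: the list of cubes met in each layer; the entries of the $A_\ell$; and the coefficients $\zeta_{v,j}$ for listed $v$ and $|j|\le C_1\log n$. Round all real numbers to multiples of $n^{-C_1}$. A code consists of $O(S\log^mn)$ numbers, each with polynomially many possible values. So there are at most $\exp(CS\log^{m+1}n)$ codes.

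If two realizations have the same code, then their fields differ by at most $n^{C-C_1}$ on the listed cubes, where $C$ does not depend on $C_1$. Their layers consequently satisfy

$$
\|u_\ell-u_\ell'\|_\infty\le n^C\big(\|u_{\ell-1}-u_{\ell-1}'\|_\infty+n^{-C_1}\big).
$$

For $C_1$ large this gives $\|u_L-u_L'\|_\infty\le1/n$. Taking one ball for each code completes the proof. $\blacksquare$
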